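# Decoupling without loss for the moment curve, and the diameter-free Vinogradov mean value theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every nondegenerate curve in $\mathbb R^k$ we prove $\ell^2$ decoupling with a constant independent of the scale, throughout the subcritical range $2\le p<k(k+1)$. The arcs may have arbitrary lengths and positions. At $p=k(k+1)$ the loss is $K^\varepsilon$, where $K$ is the number of arcs. This removes the $\varepsilon$ from Vinogradov's mean value theorem at every subcritical exponent, and proves the diameter-free Vinogradov conjecture in every degree.

## 1. Introduction

Let $k\ge2$ and $P=k(k+1)$. Let $\gamma:[0,1]\to\mathbb R^k$ be smooth and nondegenerate, meaning that $\det(\gamma',\dots,\gamma^{(k)})\ne0$. The model is the moment curve $(t,t^2,\dots,t^k)$.

Intervals are compact and have positive length. We write $t_I$ for the centre of $I$ and $\lambda I$ for its concentric dilate, and we put
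$$\Pi(I)=\Big\{\sum_{j=1}^k c_j\gamma^{(j)}(t_I):|c_j|\le|I|^j\Big\}.$$
The *canonical blocks* are the boxes $\gamma(t_\theta)+C\Pi(\theta)$, where $\theta$ runs over the partition of $[0,1]$ into intervals of length $\delta$. The *spectrum* of a function is the support of its Fourier transform.

Suppose the $f_\theta$ have spectra in the canonical blocks of the moment curve. Maldague [M] for $k=3$, and Guth and Maldague [GM] for all $k$, proved
$$\Big\|\sum f_\theta\Big\|_p\lesssim_\varepsilon\delta^{-\varepsilon}\Big\|\Big(\sum|f_\theta|^2\Big)^{1/2}\Big\|_p,\qquad 2\le p\le P/2+1.\tag{1.1}$$
The companion decoupling theorem of Bourgain, Demeter and Guth [BD, BDG] is
$$\Big\|\sum f_\theta\Big\|_p\lesssim_\varepsilon\delta^{-\varepsilon}\Big(\sum\|f_\theta\|_p^2\Big)^{1/2},\qquad 2\le p\le P.\tag{1.2}$$

For a finite set $X\subset\mathbb R$, let $J_{s,k}(X)$ count the solutions in $X$ of
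$$x_1^j+\dots+x_s^j=y_1^j+\dots+y_s^j\qquad(1\le j\le k).$$
When $X=\{1,\dots,N\}$, (1.2) gives Vinogradov's mean value theorem, also proved by Wooley [W1, W2]:
$$J_{s,k}(X)\lesssim_\varepsilon|X|^\varepsilon\big(|X|^s+|X|^{2s-k(k+1)/2}\big).\tag{1.3}$$

The exponents in these theorems are sharp, but two basic questions remain. Is the $\varepsilon$-loss necessary? And can it be made to depend only on the number of pieces? The assertion that (1.3) holds for arbitrary finite $X$ is the *diameter-free Vinogradov conjecture*; see [CDW1, Conjecture 1.2].

### Previous results

For $k=2$ much is known. Bourgain [B] showed that a loss is necessary at $p=6$, and Guth, Maldague and Wang [GMW] reduced it to a power of a logarithm. Deng, Fan, Guo, Guo and Luo [DFGGL] recently proved loss-free periodic Strichartz estimates for $p<6$; see also [PD] for decoupling for the parabola with constant loss. After work of Mudgal [Mu], Cushman, Demeter and Wu proved the diameter-free conjecture for $k=2$ [CDW1], as well as a diameter-free decoupling theorem for the parabola [CDW2].

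For $k\ge3$, to my knowledge, the position was as follows.

- Inequality (1.2) was known without loss only for $p\le2k$; see [GGPRY].
- The classical case of (1.3) was known without loss only for $s\le k+1$ [VW] and for $s>k(k+1)/2$ [BDG, W2].
- For $k=3$, Schippa [S] had replaced $\delta^{-\varepsilon}$ in (1.2) by $\exp(C\log\delta^{-1}/\log\log\delta^{-1})$.
- The diameter-free conjecture was open.

### New results

For $A\ge1$ define
$$Q_A(I)=\Big\{\int\gamma\,d\mu:\ \mu\text{ a real signed measure on }I,\ \mu(I)=1,\ \|\mu\|\le A\Big\}.$$
Thus $Q_1(I)$ is the convex hull of $\gamma(I)$, and for a large constant $A$ the set $Q_A(I)$ contains the canonical block. Call a family of intervals *$A$-separated* if distinct members satisfy
$$\operatorname{dist}(\theta,\theta')>(A-1)(|\theta|+|\theta'|).$$
For $A=1$ this just means that they are disjoint.

**Theorem 1.** *Let $\Theta$ be a finite $A$-separated family of intervals in $[0,1]$, and let $f_\theta\in L^p(\mathbb R^k)$ have spectrum in $Q_A(\theta)$.*

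*(a) If $2\le p<k(k+1)$, then*
$$\Big\|\sum f_\theta\Big\|_p\le C_{\gamma,A,p}\Big(\sum\|f_\theta\|_p^2\Big)^{1/2}.$$

*(b) If $p=k(k+1)$, the same holds with constant $C_{\gamma,A,\varepsilon}(\#\Theta)^\varepsilon$, for every $\varepsilon>0$.*

Part of the square function in (1.1) can be retained, still without loss, in the whole subcritical range.

**Corollary 2.** *For $2\le p<k(k+1)$, inequality (1.2) holds with a constant independent of $\delta$. More strongly, there is $\alpha=\alpha(p,k)>0$ such that, uniformly in $\delta$,*
$$\Big\|\sum f_\theta\Big\|_p\lesssim\Big\|\Big(\sum|f_\theta|^2\Big)^{1/2}\Big\|_p^{\alpha}\Big(\sum\|f_\theta\|_p^2\Big)^{(1-\alpha)/2}.$$

**Corollary 3.** *For every finite $X\subset\mathbb R$,*
$$|X|^s\le J_{s,k}(X)\le C_k|X|^s\qquad\text{if }s<k(k+1)/2,$$
$$J_{s,k}(X)\le C_{k,\varepsilon}|X|^{2s-k(k+1)/2+\varepsilon}\qquad\text{if }s\ge k(k+1)/2.$$
*Moreover, for $2\le p<k(k+1)$ and all $a\in\ell^2(\mathbb Z)$,*
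$$\Big\|\sum_n a_ne^{2\pi i(nx_1+\dots+n^kx_k)}\Big\|_{L^p(\mathbb T^k)}\le C_{p,k}\|a\|_2.$$

Together with the known supercritical case, this determines the order of magnitude of Vinogradov's mean value for every $s\ne k(k+1)/2$.

Theorem 1(a) fails for $p>P$, by constructive interference. It also fails at $p=P$ when $k=2$. I do not decide that endpoint for $k\ge3$, and I do not remove the loss from (1.1) itself.

### Method

To prove (b), we arrange the intervals in a tree according to their order and follow the logarithms of the length ratios along each branch. If these remain comparable for a long stretch, we gain by adapting the bilinear iteration of Guo, Li, Yung and Zorin-Kranich [GLYZ], which draws on Wooley's work. Otherwise they grow exponentially, and we prove a square function estimate with a much smaller loss (Lemma 8).

To prove (a), we group the intervals into pieces carrying a small fraction of $\sum\|f_\theta\|_p^2$. As in the high–low method of [GMW, M], we split the square function of these pieces into two parts. The high part is small because its summands lie in disjoint planar sectors; this use of sectors follows [CDW1, CDW2]. Below the critical exponent, interpolation transfers that gain to the function itself, where it outweighs the loss in (b).

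No earlier decoupling theorem is assumed. We use only classical multiplier, maximal and interpolation theorems.

## 2. Preliminaries

### Blocks

The set $Q_A(I)$ increases with $I$, is independent of the parametrisation, and commutes with affine maps, including projections.

Uniformly for $I$ in a fixed compact interval, for each $A$ there is $C$ with
$$Q_A(I)\subset\gamma(t_I)+C\Pi(I),$$
and for each $C$ the reverse inclusion holds for some $A$. The first assertion is Taylor's theorem. For the second, choose signed measures $\nu_1,\dots,\nu_k$ on $[-\frac12,\frac12]$ with $\int u^i\,d\nu_j=i!\,\delta_{ij}$ for $0\le i\le k$. Transplanted to $I$, they have mass zero and integrate $\gamma$ to $|I|^j\gamma^{(j)}(t_I)+O(|I|^{k+1})$. This proves the assertion for short $I$. For other $I$, use a concentric subinterval of fixed small length.

Since $\Pi(I)$ contains a ball of radius $c|I|^k$, for all $A,C$ there is $A'$ such that
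$$Q_A(I)+\Pi(I)+B(0,C|I|^k)\subset Q_{A'}(I).\tag{2.1}$$

### Normalisation

Call $\gamma$ *normalised* if it is smooth and nondegenerate on $\mathbb R$, with
$$\gamma_1(t)=t,\qquad1\le\gamma_2''\le3.$$
It suffices to prove Theorem 1 for normalised curves, under the hypothesis
$$\operatorname{dist}(\theta,\theta')>\tfrac34(A-1)(|\theta|+|\theta'|).\tag{2.2}$$

Indeed, cut the curve into $O_\gamma(1)$ short arcs, and treat the intervals containing a cut point by the triangle inequality. On each arc make an affine change of coordinates and use the first coordinate as the parameter. By Taylor's theorem, the rescaled arc can be made arbitrarily close to the moment curve in $C^{k+1}([-1,2])$, while ratios of lengths change by a factor of at most $4/3$. A cutoff extends it to a normalised curve.

From now on $\gamma$ is normalised. Put
$$B_A(I)=Q_A(I)\cap\{\xi:\xi_1\in I\}.$$
These sets also increase with $I$. Since $|\xi_1-t_I|\le A|I|/2$ on $Q_A(I)$,
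$$Q_A(I)\subset B_A(AI).\tag{2.3}$$

### The critical constant

Fix $A$ and a compact interval $\Omega$. For a finite family $\Theta$ of disjoint subintervals of $\Omega$, let $D(\Theta)$ be the best $\ell^2L^P$ decoupling constant for functions with spectra in the sets $B_A(\theta)$. Let $D(K)$ be its supremum over $\#\Theta\le K$. Cauchy–Schwarz gives $D(K)\le K^{1/2}$ and $D(4K)\le2D(K)$.

**Proposition 4.** *For all $A$, $\Omega$ and $\varepsilon>0$, we have $D(K)\lesssim_{\gamma,A,\Omega,\varepsilon}K^\varepsilon$.*

Under (2.2) the intervals $A\theta$ are disjoint. So Proposition 4 and (2.3) imply Theorem 1(b).

If $\Theta$ is partitioned into subfamilies $\Theta_i$ with disjoint convex hulls $I_i$, then
$$D(\Theta)\le D(\{I_i\})\max_iD(\Theta_i).\tag{2.4}$$

**Lemma 5.** *Let $\Theta$ be a finite family of disjoint intervals in $\Omega$.*

*(i) Suppose that $\operatorname{dist}(\theta,t_0)\le C|\theta|$ for all $\theta$ and one point $t_0$. Then functions with spectra in $\{\xi_1\in\theta\}$ decouple in $\ell^2L^p$ with constant $O_{C,p}(1)$, for $2\le p<\infty$.*

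*(ii) If $\operatorname{dist}(\theta,Z)\le C|\theta|$ for all $\theta$, where $\#Z\le K$, then $D(\Theta)\lesssim_CD(K)$.*

*Proof.* (i) Each interval $t_0\pm[2^j,2^{j+1}]$ meets $O(C+1)$ members. The Marcinkiewicz multiplier theorem therefore gives $\|\sum f_\theta\|_p\lesssim\|\sum\pm f_\theta\|_p$ for all choices of signs. Average over the signs, and use the inequalities of Khintchine and Minkowski.

(ii) Let $Z'$ consist of $Z$ and the midpoints between consecutive points of $Z$. Make each member meeting $Z'$ a group by itself. Group the others according to the component of $\mathbb R\setminus Z'$ containing them. There are at most $4K$ groups, their hulls are disjoint, and (i) applies to each. Now use (2.4). ∎

We also use an elementary *covering fact*. If $0<u\le|J|$, then $J$ has a family of subintervals of length $u$, with bounded overlap, such that every subinterval of $J$ of length at most $u/2$ lies in one of them. For any $\lambda$, this family splits into $O_\lambda(1)$ families with disjoint $\lambda$-dilates.

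## 3. Comparable scales

The first lemma is the iteration of Pramanik and Seeger [PS], stopped after a bounded number of steps. For the moment curve in $\mathbb R^1$ we read Proposition 4 as Plancherel's theorem.

**Lemma 6.** *Assume Proposition 4 for the moment curve in $\mathbb R^l$. Let $\Gamma$ be a smooth nondegenerate curve in $\mathbb R^l$ on a compact interval. There is $\lambda_0=\lambda_0(\Gamma,A)$ with the following property.*

*Consider at most $K$ intervals with disjoint $\lambda_0$-dilates. Suppose they lie in an interval $J$ of length $r\le1$ and each has length at least $r^M$. Then their blocks $Q_A^\Gamma(\theta)$ decouple in $\ell^2L^{l(l+1)}$ with constant $O_{\Gamma,A,M,\varepsilon}(K^\varepsilon)$.*

*Proof.* The case $r=1$ is trivial, so let $r<1$. Let $J_0\subset J$ have length $\rho$ and centre $t_0$, and put $\rho'=\rho^{(l+1)/l}$. On $J_0$, an affine map takes $\Gamma(t)$ to
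$$(t-t_0,\dots,(t-t_0)^l)+O((\rho')^l).$$
Suppose $I\subset J_0$ and $|I|\ge\rho'/2$. By (2.1) and (2.3), this map takes $Q_A^\Gamma(I)$ into the moment curve block $B_{A'}(A'(I-t_0))$. Here $A'$ depends only on $A$ and $\Gamma$. Take $\lambda_0=A'$.

The members in $J_0$ longer than $\rho'/2$ now decouple with constant $O_\varepsilon(K^\varepsilon)$. Use the covering fact to assign the other members to at most $K$ intervals of length $\rho'$. These groups also decouple with constant $O_\varepsilon(K^\varepsilon)$.

Start with $J_0=J$ and repeat inside each group. After $O_{l,M}(1)$ steps we have $\rho'\le r^M$, and no short members remain. ∎

For a family $\mathcal A$ of intervals, write
$$f_{\mathcal A}=\sum_{\theta\in\mathcal A}f_\theta,\qquad\mathcal N(\mathcal A)=\Big(\sum_{\theta\in\mathcal A}\|f_\theta\|_P^2\Big)^{1/2}.$$
The diameter of $\mathcal A$ means that of its union. Below, $L$ is a large integer, and $X\lessapprox Y$ means that $X\le C_\varepsilon L^\varepsilon Y$ for every $\varepsilon>0$. Constants may depend on all fixed parameters, but not on $L$ or on the intervals.

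**Lemma 7.** *Let $\gamma$ be the moment curve in $\mathbb R^k$. Assume Proposition 4 in lower dimensions, and assume $D(K)\lesssim_\varepsilon K^{\eta+\varepsilon}$ for some $\eta>0$. Then the following holds for all sufficiently large $M$ and $\lambda_0$.*

*Let $\tau_1,\tau_2$ be intervals of length at most $1$, at distance $1$ from each other, and put $\delta=\min|\tau_i|$. Let $\Theta_i$ be a family of at most $L^M$ subintervals of $\tau_i$ such that:*

- *its members have disjoint $\lambda_0$-dilates and lengths at least $|\tau_i|^{2M+1}$;*
- *for $0\le j\le M$, an interval of length $\delta^{2j+1}$ contains at most $2L^{M-j}$ members.*

*If each $f_\theta$ has spectrum in $B_A(\theta)$, then*
$$\big\|\min(|f_{\Theta_1}|,|f_{\Theta_2}|)\big\|_P\lessapprox L^{\eta M-3}\,\mathcal N(\Theta_1\cup\Theta_2).$$

*Proof.* Put $p_l=l(l+1)$. Let $\mathcal A,\mathcal B$ be nonempty subfamilies, one from each $\Theta_i$, in either order. For $0\le l\le k-1$, let $\beta_l(\mathcal A,\mathcal B)$ be the best constant in
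$$\int|f_{\mathcal A}|^{p_l}|f_{\mathcal B}|^{P-p_l}\le\beta_l^P\,\mathcal N(\mathcal A)^{p_l}\mathcal N(\mathcal B)^{P-p_l}.$$
Affine changes of the parameter induce affine symmetries of the moment curve, so they preserve $\beta_l$ and $D$. Hölder's inequality gives
$$\beta_l(\mathcal A,\mathcal B)\le D(\mathcal A)^{p_l/P}D(\mathcal B)^{1-p_l/P}.\tag{3.1}$$
For $l\ge1$ we have $(k-l+1)p_l=(P-p_{k-l})+(k-l)p_{l-1}$. Hence Hölder's inequality also gives
$$\beta_l(\mathcal A,\mathcal B)\le\beta_{k-l}(\mathcal B,\mathcal A)^{\frac1{k-l+1}}\,\beta_{l-1}(\mathcal A,\mathcal B)^{\frac{k-l}{k-l+1}}.\tag{3.2}$$

*Step 1: decoupling in lower degree.* Suppose $l\ge1$ and $\mathcal B$ has diameter at most $\rho\le1$. Put $u=\rho^{(k-l+1)/l}$. We claim that
$$\beta_l(\mathcal A,\mathcal B)\lessapprox\max_{\mathcal A'}\beta_l(\mathcal A',\mathcal B),\tag{3.3}$$
where $\mathcal A'\subset\mathcal A$ runs over singletons and subfamilies of diameter at most $u$.

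Translate and reflect so that $0$ belongs to a member of $\mathcal B$, and the interval $\tau_i$ containing $\mathcal A$ lies in $[1,3]$. We may assume $u<|\tau_i|$. Partition $\mathcal A$ into groups $\mathcal A'$ as follows. Members longer than $u/2$ are singletons. The others are assigned to subintervals of $\tau_i$ of length $u$ by the covering fact. If there are any such short members, then $u\ge|\tau_i|^{2M+1}$.

Write $q=p_l$, and identify $\mathbb R^l$ with the last $l$ coordinates. In these coordinates the spectrum of $f_{\mathcal B}$ lies in $B(0,Cu^l)$. Choose $\phi\ge0$ on $\mathbb R^l$ with $\|\phi\|_q=1$ and spectrum in $B(0,u^l)$, comparable to a multiple of $(1+u^l|y|)^{-l-1}$. Such a function is obtained by convolving this weight with a nonnegative band-limited Schwartz function. A reproducing formula and Hölder's inequality give
$$|f_{\mathcal B}(x)|^{P-q}\lesssim\int_{\mathbb R^l}|f_{\mathcal B}(x-y)|^{P-q}\phi(y)^q\,dy.$$
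Therefore
$$\int|f_{\mathcal A}|^q|f_{\mathcal B}|^{P-q}\lesssim\int|f_{\mathcal B}(x)|^{P-q}\,\|f_{\mathcal A}(x+\cdot)\phi\|_{L^q(\mathbb R^l)}^q\,dx.$$

The projected curve $\Gamma(t)=(t^{k-l+1},\dots,t^k)$ is nondegenerate on $[1,3]$. Each group $\mathcal A'$ is attached to an interval $I$ of length at least $u/2$. By (2.1), the function $f_{\mathcal A'}(x+\cdot)\phi$ has spectrum in $Q^\Gamma_{A'}(I)$.

Apply Lemma 6 to the long members, and to each of $O(1)$ separated families of intervals of length $u$. By Minkowski's inequality, the last integral is
$$\lessapprox\Big(\sum_{\mathcal A'}\Big(\iint|f_{\mathcal A'}(x+y)|^q|f_{\mathcal B}(x)|^{P-q}\phi(y)^q\,dx\,dy\Big)^{2/q}\Big)^{q/2}.$$
Translation preserves spectra and norms. Applying the definition of $\beta_l(\mathcal A',\mathcal B)$ for each $y$ proves (3.3).

*Step 2: iteration.* For $s>0$, let $Y_l(s)$ be the maximum of $\beta_l(\mathcal A,\mathcal B)$ over pairs in which $\mathcal B$ has diameter at most $\delta^s$. Put $Y_l(s)=0$ if there is no such pair. By (3.1) and the counting hypothesis,
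$$Y_l(s)\lessapprox L^{\eta M},\qquad Y_0(s)\lessapprox L^{\eta(M+2-s/2)}\quad(0<s\le2M).\tag{3.4}$$
In (3.3), use (3.1) for singletons and (3.2) for the other subfamilies. For $1\le l\le k-1$ this gives
$$Y_l(s)\lessapprox L^{\eta M(1-2/P)}+Y_{k-l}\big(\tfrac{k-l+1}{l}s\big)^{\frac1{k-l+1}}\,Y_{l-1}(s)^{\frac{k-l}{k-l+1}}.\tag{3.5}$$

Set $a_0^{(m)}=1/2$ for all $m$. For $1\le l\le k-1$ set
$$a_l^{(0)}=0,\qquad a_l^{(m+1)}=\frac1l\,a_{k-l}^{(m)}+\frac{k-l}{k-l+1}\,a_{l-1}^{(m)}.$$
When we sum over $l$, each $a_j^{(m)}$ with $1\le j\le k-1$ has coefficient $\frac1{k-j}+\frac{k-j-1}{k-j}=1$. Hence
$$\sum_{l=1}^{k-1}a_l^{(m)}=\frac{m(k-1)}{2k}.\tag{3.6}$$

Choose integers $m_0\ge2k(2+3/\eta)$ and $M\ge Pm_0k^{m_0}$. Induction on $m$, using (3.4) and (3.5), gives
$$Y_l(s)\lessapprox L^{\eta(M+2-a_l^{(m)}s)}\qquad(0\le m\le m_0,\ 0<s\le k^{m_0-m}).$$
Indeed, the argument $s$ increases by a factor of at most $k$ in (3.5). The first term in (3.5) is acceptable because $a_l^{(m)}s\le m_0k^{m_0}\le M/P$.

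By (3.6), some $l\ge1$ has $a_l^{(m_0)}\ge m_0/(2k)$. For this $l$ we obtain $Y_l(1)\lessapprox L^{\eta M-3}$. Finally, take $\mathcal B$ to be the family in the shorter $\tau_i$, and $\mathcal A$ the other family. ∎

## 4. Rapidly separating scales

The point of the next lemma is that the power of $U$ does not grow with the number of levels.

**Lemma 8.** *There are constants $\lambda_0,C_0$, depending only on $A$ and $k$, with the following property. Let $\mathcal T_0=\{I\},\mathcal T_1,\dots,\mathcal T_R$ be finite families of intervals, each with disjoint $\lambda_0$-dilates. For $0\le i<R$ suppose that:*

- *each $\theta\in\mathcal T_{i+1}$ lies in some $\tau\in\mathcal T_i$, and each $\tau$ contains at most $U$ such $\theta$;*
- *for each $\tau$, the dilates $(\lambda_0|I|/|\tau|)\theta$ of these intervals are disjoint.*

*If $f_\theta$ has spectrum in $Q_A(\theta)$ for $\theta\in\mathcal T_R$, then*
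$$\Big\|\sum f_\theta\Big\|_P\le C_0^RU^{C_0}\Big\|\Big(\sum|f_\theta|^2\Big)^{1/2}\Big\|_P.$$

*Proof.* By fixing $x_3,\dots,x_k$ we may work in the plane. After parabolic rescaling we may assume $I=[0,1]$ and $\gamma_2'(0)=0$. We still have $1\le\gamma_2''\le3$.

For any interval $\tau$ in the tree, let $f_\tau$ be the sum of the $f_\theta$ below it. Its spectrum lies in the disc of radius $2A|\tau|$ about $\gamma(t_\tau)$. Let $E_\tau$ be a standard smooth Fourier multiplier that equals $1$ near this disc and is supported in its double.

Fix $i$. For arbitrary functions $h=(h_\theta)_{\theta\in\mathcal T_{i+1}}$, define
$$(Th)_\tau=\sum_{\theta\subset\tau}E_\theta h_\theta,\qquad\tau\in\mathcal T_i.$$
Then $T$ takes $(f_\theta)_{\mathcal T_{i+1}}$ to $(f_\tau)_{\mathcal T_i}$.

The kernels of the $E_\theta$ have radially decreasing majorants with bounded integrals. So $h\mapsto(E_\theta h_\theta)$ is bounded on $L^P(\ell^a)$ for $1\le a<\infty$. For $a>1$ this follows from the Fefferman–Stein maximal inequality. For $a=1$ it follows by duality from the Hardy–Littlewood maximal inequality. In particular,
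$$\|Th\|_{L^P(\ell^1)}\lesssim\|h\|_{L^P(\ell^1)}.\tag{4.1}$$

We claim that, for some $r=r(P)\in(1,2)$,
$$\|Th\|_{L^P(\ell^2)}\lesssim\|h\|_{L^P(\ell^2)}+U\|h\|_{L^P(\ell^{2r})}.\tag{4.2}$$
Expand $\sum_\tau|(Th)_\tau|^2$. The diagonal gives the first term. The rest is a sum of at most $U^2$ expressions $\sum_\tau G_\tau$. Here each $G_\tau$ is zero or equals $E_\theta h_\theta\,\overline{E_{\theta'}h_{\theta'}}$ for one pair of distinct $\theta,\theta'\subset\tau$.

The spectrum of such a $G_\tau$ lies in a disc $\Delta_\tau$ with centre $\zeta=\gamma(t_\theta)-\gamma(t_{\theta'})$ and radius
$$4A(|\theta|+|\theta'|)\le8A|\tau||\zeta_1|/\lambda_0.$$
We have $\zeta_2/\zeta_1\in\gamma_2'(\tau)$. If $\lambda_0$ is large, the slope $\xi_2/\xi_1$ on $2\Delta_\tau$ is therefore within $|\tau|$ of $\gamma_2'(\tau)$. Since $\gamma_2''\ge1$, the discs $2\Delta_\tau$ are disjoint.

Let $V_\tau$ be a standard smooth multiplier that equals $1$ near $\Delta_\tau$ and is supported in $2\Delta_\tau$. The map $v\mapsto(V_\tau v)$ is bounded from $L^2$ to $L^2(\ell^2)$. By the maximal theorem it is also bounded from $L^a$ to $L^a(\ell^\infty)$ for every $a>1$.

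Put $q=P/2$. Interpolation shows that this map is bounded from $L^{q'}$ to $L^{q'}(\ell^{r'})$ for some $r'\in(2,\infty)$. By duality and Hölder's inequality,
$$\Big\|\sum G_\tau\Big\|_q\lesssim\|(G_\tau)\|_{L^q(\ell^r)}\lesssim\|h\|_{L^P(\ell^{2r})}^2.$$
This proves (4.2).

Now put $\omega=U^{r'}$, and define a norm on finite sequences by
$$|a|_*=\inf\{\|a'\|_1+\omega\|a''\|_2:\ a=a'+a''\}.$$
Suppose $|a|_*=1$, and take a decomposition of cost at most $2$. The entries of $a''$ of modulus greater than $\omega^{-2}$ have $\ell^1$ norm at most $4$. Move them to $a'$. We then have
$$\|a'\|_1\lesssim1,\qquad\|a''\|_2\lesssim\omega^{-1},\qquad\|a''\|_{2r}\lesssim\omega^{-1/r-2/r'}=(\omega U)^{-1}.$$

By homogeneity, make such a decomposition $h(x)=h'(x)+h''(x)$ measurably at every point. Apply (4.1) to $h'$ and (4.2) to $h''$. This gives
$$\big\||Th|_*\big\|_P\le C\big\||h|_*\big\|_P,$$
with $C$ independent of $U$. Iterate this $R$ times. On a sequence with one entry, $|\cdot|_*$ is the absolute value. On the last level, use $|a|_*\le\omega\|a\|_2$. ∎

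## 5. Proof of Proposition 4

We induct on $k$. In each dimension we treat the moment curve first, and then a general normalised curve. By the triangle inequality we may assume $|\Omega|=1$. Let
$$\eta=\inf\{\eta'\ge0:\ D(K)\lesssim K^{\eta'}\},$$
and suppose that $\eta>0$.

Choose an integer $M\ge4/\eta$. For the moment curve, also take it large enough for Lemma 7. Choose $\lambda_0\ge3$ large enough for Lemmas 6–8, and put $\lambda=\lambda_0+1$ and $M'=2M^2$. Choose an integer $N$ so large that
$$\eta N/4+(C_0+1)M'\le\eta(N-1),\tag{5.1}$$
and put $\kappa=\eta/(4N)$. We shall prove
$$D(L^N)\lessapprox L^{\eta N-\kappa\eta}.\tag{5.2}$$
Since $D$ is nondecreasing, this contradicts the definition of $\eta$.

### The tree

Let $\#\Theta\le L^N$, and list its members from left to right. For $0\le n\le N$, cut the list into consecutive runs of $L^{N-n}$ members, the last possibly shorter. The hulls of these runs are the *nodes of level $n$*. Each node has at most $L$ children, and the leaves are the members of $\Theta$.

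When we pass to a subfamily $\Theta'$, we keep the same intervals as nodes and discard those with no leaf in $\Theta'$. Suppose that, inside each node of level $a$, the remaining nodes of level $b$ have decoupling constant at most $E$. Then (2.4) gives
$$D(\Theta')\le D(L^a)\,E\,D(L^{N-b})\lessapprox E\,L^{\eta(N-b+a)}.\tag{5.3}$$

### Step 1: separation

Consider the children of a node. While some point lies in the $\lambda$-dilates of more than $L^\kappa$ remaining children, select that point and remove those children. Call the removed children *crowded*.

At most $L^{1-\kappa}$ points are selected. By Lemma 5(ii), the crowded children have decoupling constant $\lessapprox L^{(1-\kappa)\eta}$. By (5.3), the leaves with a crowded ancestor at a given level have constant $\lessapprox L^{\eta N-\kappa\eta}$. Summing over the levels disposes of all leaves that are crowded or have a crowded ancestor.

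The dilates of the remaining children have overlap at most $L^\kappa$. Colour them greedily from left to right with at most $L^\kappa$ colours, so that dilates of the same colour are disjoint. Sort the remaining leaves by the sequence of colours along their branches. There are at most $L^{\kappa N}=L^{\eta/4}$ classes.

Within one class, all nodes of a given level have disjoint $\lambda$-dilates. For siblings this follows from the colouring. For other pairs it follows because $\tau\subset\sigma$ implies $\lambda\tau\subset\lambda\sigma$. It now suffices to show that each class has constant
$$\lessapprox L^{\eta(N-1)}.\tag{5.4}$$

For a leaf with branch $I_0\supset\dots\supset I_N$, put
$$d_n=\log(|I_{n-1}|/|I_n|)\ge0.$$
For $2\le n\le N-M$, call the leaf *regular at $n$* if $d_{n+j}\le2d_n$ for all $1\le j\le M$. Since $N$ is fixed, we may treat separately the leaves regular at each $n$ and the leaves that are never regular.

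### Step 2: leaves regular at $n$

Restrict the tree to these leaves. A node $\tau$ of level $n$ determines the value of $d_n$. Its descendants of level $n+j$ have length at least
$$|\tau|e^{-2jd_n}\qquad(0\le j\le M).\tag{5.5}$$
In any scaling in which the parent of $\tau$ has length at most $1$, we have $|\tau|\le e^{-d_n}$. In such a scaling, (5.5) is at least $|\tau|^{2j+1}$.

*The moment curve.* Fix a node of level $n-2$. Let $f$ be a sum of functions attached to its descendants of level $n+M$, and let $\mathcal N$ be the $\ell^2$ sum of their $L^P$ norms. Write $\sigma$ for its children and $\tau$ for its grandchildren. Considering the two largest values of $|f_\sigma|$ gives the pointwise bound
$$|f|\le\max_\sigma|f_\sigma|+L^2\max_{\tau_1,\tau_2}\min(|f_{\tau_1}|,|f_{\tau_2}|),$$
where $\tau_1,\tau_2$ have different parents. The first term has $L^P$ norm at most $D(L^{M+1})\mathcal N$.

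For a pair in the second term, rescale so that $\operatorname{dist}(\tau_1,\tau_2)=1$. By separation, both parents now have length at most $1$. So the descendants of $\tau_i$ of level $n+j$ have length at least $|\tau_i|^{2j+1}\ge\delta^{2j+1}$, where $\delta=\min|\tau_i|$. An interval of length $\delta^{2j+1}$ meets at most two of them. It therefore contains at most $2L^{M-j}$ descendants of $\tau_i$ of level $n+M$.

Thus Lemma 7 applies. There are at most $L^4$ pairs, so the second term has norm
$$\lessapprox L^{2+4/P+\eta M-3}\mathcal N\le L^{\eta M}\mathcal N.$$
We can use (5.3) with $a=n-2$, $b=n+M$ and $E\lessapprox L^{\eta(M+1)}$. This proves (5.4) for these leaves.

*A general curve.* Here the proposition is already known for the moment curve in $\mathbb R^k$. The descendants of $\tau$ of level $n+M$ have length at least $|\tau|^{2M+1}$. By Lemma 6 their decoupling constant is $\lessapprox1$. Again (5.3) gives (5.4).

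### Step 3: leaves that are never regular

For such a leaf, put
$$b_n=\log(|I_1|/|I_n|)=d_2+\dots+d_n,\qquad d_n^*=\max_{2\le i\le n}d_i.$$
Failure of regularity at an index attaining this maximum shows that
$$d_{n+M}^*>2d_n^*\qquad(2\le n\le N-M).$$
Summing a geometric series gives $b_n\le2Md_n^*$. If $n\ge2$ and $n+M'\le N$, it follows that
$$d_{n+M'}^*\ge2^{2M}d_n^*\ge b_n,\qquad d_{n+M'}^*>d_{n+M}^*.$$
So some $n'\in(n+M,n+M']$ has $d_{n'}\ge b_n$. This also holds for $n=1$, since $b_1=0$. We obtain levels $1=n_0<n_1<\dots<n_R\le N$ with
$$M<n_{i+1}-n_i\le M',\qquad d_{n_{i+1}}\ge b_{n_i},\qquad N-n_R<M'.$$

Sort the leaves by this sequence, which has at most $2^N$ possible values. Sort them further by the position of $I_{n_i}$ among its siblings, for each $1\le i\le R$. This produces at most $L^R\le L^{\eta N/4}$ subclasses for each sequence.

Fix a subclass and a node $I$ of level $1$. Let $\mathcal T_i$ consist of the remaining nodes of level $n_i$ inside $I$. Suppose $\theta\in\mathcal T_{i+1}$ has parent $\sigma$ and lies in $\tau\in\mathcal T_i$. Then $|\theta|/|\sigma|\le|\tau|/|I|$, so
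$$(\lambda_0|I|/|\tau|)\theta\subset\lambda\sigma.$$
Distinct members of $\mathcal T_{i+1}$ have distinct parents, because they occupy the same position among their siblings. So these dilates are disjoint, and Lemma 8 applies with $U=L^{M'}$. By Minkowski's inequality, its conclusion implies decoupling with the same constant.

Use Cauchy–Schwarz on the first level and on the last $N-n_R$ levels, and sum over the subclasses. The resulting constant is
$$\lesssim L^{\eta N/4}\,L^{1/2}\,L^{C_0M'}\,L^{M'/2}\le L^{\eta(N-1)},$$
by (5.1). This completes the proof of (5.4), and hence of (5.2). Proposition 4 and Theorem 1(b) follow. ∎

## 6. Removing the loss

We first record a formula for differences of frequencies. Let $\theta$ lie to the left of $\theta'$, and let $\xi\in Q_A(\theta)$ and $\xi'\in Q_A(\theta')$ be represented by measures $\mu$ and $\mu'$. Then
$$\xi'-\xi=\int\gamma'(t)w(t)\,dt,\qquad w(t)=\mu'((t,\infty))-\mu((t,\infty)).\tag{6.1}$$
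The function $w$ equals $1$ between the two intervals and vanishes outside their hull. On the intervals themselves, $-\frac{A-1}2\le w\le\frac{A+1}2$.

The next lemma is the Fefferman–Córdoba $L^4$ argument, in the form suggested by [GPRY].

**Lemma 9.** *If $\lambda$ is large in terms of $A$, the intervals $\lambda\tau$ are disjoint, and $h_\tau\in L^4$ has spectrum in $Q_A(\tau)$, then*
$$\Big\|\sum h_\tau\Big\|_4\lesssim\Big\|\Big(\sum|h_\tau|^2\Big)^{1/2}\Big\|_4.\tag{6.2}$$

*Proof.* Apply (6.1) to $\tau<\tau'$, with $d=\operatorname{dist}(\tau,\tau')$. For large $\lambda$ we have $\int w>0$ and
$$\int(\gamma_2'(t)-\gamma_2'(t_\tau))w(t)\,dt\ge d^2/2-O(Ad^2/\lambda)>0.$$
There is a symmetric inequality at $t_{\tau'}$. Thus $\xi_1'>\xi_1$, and the slope $(\xi_2'-\xi_2)/(\xi_1'-\xi_1)$ lies strictly between $\gamma_2'(t_\tau)$ and $\gamma_2'(t_{\tau'})$.

Take frequencies $\xi^1,\dots,\xi^4$ from four distinct intervals, in increasing order. If the sum of two equals the sum of the other two, the first coordinates force $\xi^2-\xi^1=\xi^4-\xi^3$. The slopes rule this out. Hence $\int h_{\tau_1}h_{\tau_2}\overline{h_{\tau_3}h_{\tau_4}}=0$ whenever the four indices are distinct.

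Write $h=\sum h_\tau$, and let $S$ be the square function. By inclusion–exclusion, $|h|^4$ differs from the sum over distinct indices by $O(S^2|h|^2+S^4)$. Therefore
$$\|h\|_4^4\lesssim\|S\|_4^2\|h\|_4^2+\|S\|_4^4,$$
which gives (6.2). ∎

**Lemma 10.** *Let $p>2$. If $p\le4$, put $p_1=2$; otherwise let $p<p_1<\infty$. For a finite family of intervals $\tau\subset\Omega$, suppose that $Q_A(\tau)+\Pi(\tau)\subset Q_{A'}(\tau)$. Suppose also that all functions with spectra in the sets $Q_{A'}(\tau)$ satisfy (6.2), and decouple in $\ell^2L^{p_1}$ with constant $E\ge1$.*

*Then there is $\alpha=\alpha(p,p_1)>0$ such that, whenever $f_\tau\in L^p$ has spectrum in $Q_A(\tau)$,*
$$\Big\|\sum f_\tau\Big\|_p\lesssim E\,\|S\|_p^\alpha\Big(\sum\|f_\tau\|_p^2\Big)^{(1-\alpha)/2},\qquad S=\Big(\sum|f_\tau|^2\Big)^{1/2}.$$

*Proof.* Discard zero functions, put $m_\tau=\|f_\tau\|_p^2$, and normalise so that $\sum m_\tau=1$. Then $\|S\|_p\le1$. Write $F_\tau=m_\tau^{-1/2}f_\tau$, and define
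$$|y|_\tau=\sup_{\xi\in\Pi(\tau)}|y\cdot\xi|,\qquad F_\tau^*(x)=\sup_y\frac{|F_\tau(x-y)|}{(1+|y|_\tau)^k}.$$
After a modulation and a linear change of variables, $F_\tau$ has spectrum in a fixed ball. Peetre's maximal inequality therefore gives $\|F_\tau^*\|_p\lesssim1$. Also $|F_\tau|\le F_\tau^*$, and
$$(1+|y|_\tau)^{-k}\le F_\tau^*(x-y)/F_\tau^*(x)\le(1+|y|_\tau)^k.$$

Let $\psi_\tau\ge0$ have integral $1$ and spectrum in $\Pi(\tau)$, obtained from a fixed Schwartz function by a linear change of variables. For complex $z$ put
$$h_{\tau,z}=f_\tau\cdot\big((F_\tau^*)^z*\psi_\tau\big),\qquad H_z=\sum_\tau h_{\tau,z}.$$
These functions are analytic in $z$, and $h_{\tau,0}=f_\tau$. The spectrum of $h_{\tau,z}$ lies in $Q_{A'}(\tau)$. For $\operatorname{Re}z$ in a bounded range,
$$|h_{\tau,z}|\lesssim m_\tau^{1/2}|F_\tau|(F_\tau^*)^{\operatorname{Re}z}.$$

On the line $\operatorname{Re}z=p/p_1-1$ we have $\|h_{\tau,z}\|_{p_1}\lesssim m_\tau^{1/2}$, and so $\|H_z\|_{p_1}\lesssim E$.

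On the line $\operatorname{Re}z=p/4-1$, (6.2) gives
$$\|H_z\|_4^4\lesssim\int\Big(\sum m_\tau|F_\tau|^2(F_\tau^*)^{p/2-2}\Big)^2.$$
If $p>4$, Cauchy–Schwarz bounds the integrand by $S^2\sum m_\tau(F_\tau^*)^{p-2}$. If $p\le4$, the integrand is at most $(\sum m_\tau|F_\tau|^{p/2})^2\le S^p$, by Jensen's inequality. In both cases the integral is $\lesssim\|S\|_p^2$.

Write $1/p=(1-\vartheta)/4+\vartheta/p_1$, where $0\le\vartheta<1$. This interpolation parameter corresponds to $z=0$. The three-lines theorem, applied as in the proof of the Riesz–Thorin theorem, gives
$$\|H_0\|_p\lesssim E^\vartheta\|S\|_p^{(1-\vartheta)/2}.$$
Take $\alpha=(1-\vartheta)/2$. ∎

### Proof of Theorem 1(a)

The case $p=2$ is Plancherel's theorem, so let $2<p<P$. Fix a finite family $\Theta$ satisfying (2.2). Let $\mathcal D$ be its best $\ell^2L^p$ decoupling constant, so that $1\le\mathcal D<\infty$. Take functions with $\sum\|f_\theta\|_p^2=1$, and call $\|f_\theta\|_p^2$ the *mass* of $\theta$.

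Let $K$ be a large integer. All implicit constants below are independent of $K$ and $\Theta$. Choose $A'$ by (2.1). Then choose $\lambda\ge\max(A',16)$ large enough for Lemma 9 with parameter $A'$.

*Step 1: grouping by mass.* Scan $\Theta$ from left to right. Whenever the mass accumulated since the last mark exceeds $1/K$, mark a point of the current interval. Also mark $0$ and $1$. This gives a set $Z$ of at most $K+2$ points. The members contained in any one component of $[0,1]\setminus Z$ have total mass at most $1/K$.

Call $\theta$ *exceptional* if $\operatorname{dist}(\theta,Z)\le(20\lambda+2)|\theta|$. Apply Lemma 5(i) at each point of $Z$, using the disjoint intervals $A\theta$. The sum of the exceptional $f_\theta$ has $L^p$ norm $O(K)$.

Consider the maximal dyadic intervals $W\subset[0,1]$ satisfying $\operatorname{dist}(W,Z)\ge10\lambda|W|$. They cover $[0,1]\setminus Z$, and maximality gives $\operatorname{dist}(W,Z)<(20\lambda+1)|W|$. Assign each nonexceptional $\theta$ to one $W$ containing its centre. Then $|\theta|<|W|$, so $\theta\subset\tau:=3W$.

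On $\lambda\tau$, the distance to $Z$ is comparable to $\lambda|\tau|$. Consequently each $\lambda\tau$ meets only $O(\lambda)$ others, and the $\tau$ split into $O(\lambda)$ classes with disjoint $\lambda$-dilates. Fix one class.

Let $f_\tau$ be the sum of the functions assigned to $\tau$, and let $m(\tau)$ be their total mass. Since $\tau$ misses $Z$,
$$m(\tau)\le1/K,\qquad\sum m(\tau)\le1,\qquad\|f_\tau\|_p^2\le\mathcal D^2m(\tau).\tag{6.3}$$

We have $\operatorname{dist}(\tau,Z)\lesssim|\tau|$. By (2.3), Lemma 5(ii) and Proposition 4, the blocks $Q_{A'}(\tau)$ decouple in $\ell^2L^P$ with constant $O_\varepsilon(K^\varepsilon)$, however many of them there are. They are also disjoint, so they decouple in $L^2$. Lemmas 9 and 10 now give
$$\Big\|\sum f_\tau\Big\|_p\lesssim_\varepsilon K^\varepsilon\,\Big\|\sum|f_\tau|^2\Big\|_{p/2}^{\alpha/2}\,\mathcal D^{1-\alpha}.\tag{6.4}$$

*Step 2: a gain in the square function.* Put $q=p/2>1$ and
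$$G_\tau=|f_\tau|^2-\sum_{\theta\text{ assigned to }\tau}|f_\theta|^2.$$
By (6.3), $\|G_\tau\|_q\le2\mathcal D^2m(\tau)$.

Apply (6.1) to distinct $\theta,\theta'\subset\tau$. By (2.2), the positive and negative parts of $w$ satisfy $\int w_+>\frac32\int w_-$. Hence $\int|w|\le5\int w$. Since $|\gamma_2'(t)-\gamma_2'(t_\tau)|\le\frac32|\tau|$ on $\tau$, the spectrum of $G_\tau$ is a compact subset of the double sector
$$\Sigma_\tau=\{\xi:\ \xi_1\ne0,\ |\xi_2/\xi_1-\gamma_2'(t_\tau)|<8|\tau|\}.$$
These sectors are disjoint, because $\lambda\ge16$ and $\gamma_2''\ge1$.

Let $R_\tau$ be the Fourier projection onto $\Sigma_\tau$. It is a combination of the identity and a product of two directional Hilbert transforms. So it is uniformly bounded on $L^a$ for each $1<a<\infty$.

The map $(v_\tau)\mapsto\sum R_\tau v_\tau$ is therefore bounded from $\ell^1(L^a)$ to $L^a$. By Plancherel's theorem it is also bounded from $\ell^2(L^2)$ to $L^2$. By interpolation, it is bounded from $\ell^r(L^q)$ to $L^q$ for some $r=r(p)>1$. With $c=1-1/r>0$, (6.3) gives
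$$\Big\|\sum G_\tau\Big\|_q\lesssim\mathcal D^2\Big(\sum m(\tau)^r\Big)^{1/r}\le\mathcal D^2K^{-c}.$$
The diagonal terms have total $L^q$ norm at most $1$. Hence
$$\Big\|\sum|f_\tau|^2\Big\|_{p/2}\lesssim1+\mathcal D^2K^{-c}.\tag{6.5}$$

*Step 3: absorption.* Insert (6.5) into (6.4), sum over the classes, and add the exceptional part. Taking the supremum over the functions gives
$$\mathcal D\le CK+C_\varepsilon K^\varepsilon\mathcal D^{1-\alpha}+C_\varepsilon K^{\varepsilon-c\alpha/2}\mathcal D.$$
Take $\varepsilon=c\alpha/4$. Then fix $K$, independently of $\Theta$, so that the last term is at most $\mathcal D/2$. We obtain $\mathcal D\lesssim1+\mathcal D^{1-\alpha}$. Since $\alpha>0$, it follows that $\mathcal D\lesssim1$. ∎

## 7. Proofs of the corollaries

*Corollary 2.* The canonical blocks lie in $Q_A(\theta)$ for a fixed $A$. For any fixed $\lambda$, a partition into equal intervals splits into $O(\lambda)$ families with disjoint $\lambda$-dilates. Theorem 1(a) on each family gives the first assertion.

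The second assertion is Plancherel's theorem when $p=2$. For $p>2$, apply Lemmas 9 and 10 to each family, choosing $p_1\in(p,P)$ if $p>4$. By Theorem 1(a), we may take $E=O(1)$. ∎

*Corollary 3.* Let $\gamma$ be the moment curve, and put
$$F(x)=\sum_{t\in X}a_te^{2\pi ix\cdot\gamma(t)}.$$
The function $|F|^p$ is almost periodic. Write $\mathbf M|F|^p$ for its mean value. This is unchanged by affine changes of $t$, so we may assume $X\subset(0,1)$.

Choose a $2$-separated family of intervals $\theta_t$ centred at the points of $X$. The point $\gamma(t)$ is interior to $Q_2(\theta_t)$, because this set contains $\gamma(t)+\frac12(Q_1(\theta_t)-Q_1(\theta_t))$.

Let $\psi\ne0$ be a Schwartz function with compact spectrum. For large $T$, Theorem 1 applies to the functions $a_te^{2\pi ix\cdot\gamma(t)}\psi(x/T)$. Letting $T\to\infty$ gives
$$(\mathbf M|F|^p)^{1/p}\lesssim\|a\|_2\quad(2\le p<P),\qquad(\mathbf M|F|^P)^{1/P}\lesssim_\varepsilon|X|^\varepsilon\|a\|_2.$$

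When the original set $X$ consists of integers, the mean value is the integral over $\mathbb T^k$. This proves the last assertion of the corollary.

When all $a_t=1$, we have $\mathbf M|F|^{2s}=J_{s,k}(X)$. The first estimate gives the upper bound for $2s<P$, and the diagonal solutions give the lower bound. For $2s\ge P$, use $|F|^{2s}\le|X|^{2s-P}|F|^P$ and the second estimate. ∎

## References

[B] J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, *Geom. Funct. Anal.* 3 (1993).

[BD] J. Bourgain, C. Demeter, The proof of the $\ell^2$ decoupling conjecture, *Ann. of Math.* 182 (2015).

[BDG] J. Bourgain, C. Demeter, L. Guth, Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three, *Ann. of Math.* 184 (2016).

[CDW1] A. Cushman, C. Demeter, S. Wu, Near optimal three-fold additive energy bound for points on convex curves, arXiv:2608.12316.

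[CDW2] A. Cushman, C. Demeter, S. Wu, Diameter-free reverse inequalities and superorthogonality, arXiv:2609.13105.

[DFGGL] Y. Deng, C. Fan, S. Guo, Z. Guo, Y. Luo, Sharp Strichartz estimates on the one-dimensional torus, arXiv:2609.18670.

[GGPRY] P. Gressman, S. Guo, L. Pierce, J. Roos, P.-L. Yung, Reversing a philosophy: from counting to square functions and decoupling, arXiv:1906.05877.

[GLYZ] S. Guo, Z. K. Li, P.-L. Yung, P. Zorin-Kranich, A short proof of $\ell^2$ decoupling for the moment curve, arXiv:1912.09798.

[GM] L. Guth, D. Maldague, A sharp square function estimate for the moment curve in $\mathbb R^n$, arXiv:2309.13759.

[GMW] L. Guth, D. Maldague, H. Wang, Improved decoupling for the parabola, *J. Eur. Math. Soc.* 26 (2024).

[GPRY] P. Gressman, L. Pierce, J. Roos, P.-L. Yung, A new type of superorthogonality, *Proc. Amer. Math. Soc.* 152 (2024).

[M] D. Maldague, A sharp square function estimate for the moment curve in $\mathbb R^3$, *Invent. Math.* 238 (2024).

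[Mu] A. Mudgal, Diameter-free estimates for the quadratic Vinogradov mean value theorem, *Proc. Lond. Math. Soc.* 126 (2023).

[PD] *Parabola decoupling inequalities with constant loss*, arXiv:2612.14426.

[PS] M. Pramanik, A. Seeger, $L^p$ regularity of averages over curves and bounds for associated maximal operators, *Amer. J. Math.* 129 (2007).

[S] R. Schippa, Decoupling for complex curves and improved decoupling for the cubic moment curve, arXiv:2302.10884.

[VW] R. C. Vaughan, T. D. Wooley, A special case of Vinogradov's mean value theorem, *Acta Arith.* 79 (1997).

[W1] T. D. Wooley, The cubic case of the main conjecture in Vinogradov's mean value theorem, *Adv. Math.* 294 (2016).

[W2] T. D. Wooley, Nested efficient congruencing and relatives of Vinogradov's mean value theorem, *Proc. Lond. Math. Soc.* 118 (2019).
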